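# Small subgraphs of prescribed minimum degree: all degrees and all densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős, Faudree, Rousseau and Schelp asked how small a subgraph of minimum degree $s$ must exist in an $n$-vertex graph of average degree $d$. We show that for every $s\ge3$ and all $2s\le d\le n^{1-2/s}$, the answer is $nd^{-s/(s-2)}$ up to a factor polylogarithmic in $d$. Previously this was known only for even $s$, and only up to a factor $(\log n)^{180}$.

## 1. Introduction

Fix an integer $s\ge3$. A *core* is a non-empty subgraph of minimum degree at least $s$. Let $u(G)$ be the least order of a core in $G$, or $\infty$ if there is none. Every graph of average degree at least $2s$ has a core. For $2s\le d\le n-1$, let $u(n,d,s)$ be the maximum of $u(G)$ over $n$-vertex graphs of average degree at least $d$. Put
$$\tau=nd^{-s/(s-2)}.$$
Throughout, $c$ and $C$ are positive constants that depend only on $s$ and may change from line to line. Logarithms are natural.

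**Previous results.** The problem of estimating $u(n,d,s)$ comes from [5].

* Random graphs give $u(n,d,s)\ge c\tau$; see [9].
* For $d\le n^{1-2/s}$, Janzer, Sudakov and Tomon [9] found subgraphs of *average* degree at least $s$ on $\tau(\log d)^{C}$ vertices, and suggested that the same holds for minimum degree. For minimum degree their theorem gives only $nd^{-s/(s-1)}(\log d)^C$.
* Hunter, B. Janzer, O. Janzer and Sudakov [7] proved $u(n,d,s)\le C\max\{\tau(\log n)^{180},\log n\}$ for **even** $s$. They call the odd case the main remaining problem.
* For fixed $\varepsilon>0$ and $d\ge n^{1-2/s+\varepsilon}$, there is a core of bounded order. This is due to Jiang and Newman [10] for even $s$, to O. Janzer [8] for $s=3$, and to [7] for odd $s\ge5$.

**New result.** Let $\beta=s/(s-2)$ if $s$ is even, $\beta=4$ if $s=3$, and $\beta=6$ if $s\ge5$ is odd.

**Theorem 1.** *Let $s\ge 3$ and $2s\le d\le n-1$.*

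*(a) If $d\le n^{1-2/s}$, then $u(n,d,s)\le C\tau(\log d)^{s+7}$.*

*(b) For all $d$, we have $u(n,d,s)\le C\big(1+\tau(\log n)^{\beta}\big)\log d$. In particular,*
$$u(n,d,s)\le C\max\{\tau(\log n)^7,\ \log n\},$$
*and for even $s$ the exponent $7$ can be replaced by $3$.*

*(c) If $d=n^{1-2/s+\varepsilon}$ with $\varepsilon\ge12\log\log n/\log n$, then $u(n,d,s)\le C/\varepsilon$.*

Part (b) extends the main theorem of [7] to odd $s$, and lowers its exponent from $180$ to $3$ for even $s$. Part (a) is the statement suggested in [9]. It is new for even $s$ as well. It is non-trivial for large constant $d$, whereas the bound in [7] is trivial for $d\le(\log n)^{90}$. Part (c) makes the bounded-order results uniform in $\varepsilon$.

**Method.** We construct many vertex sets that have the same set of low-degree vertices, and combine a few of them into a core. This plan comes from [7], as do the ideas of replacing the edges of a pattern by matchings, running a stationary random walk, and using sunflowers. There are two main new ingredients.

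The first is a pattern for odd $s\ge5$, built from a three-edge path by repeated copying. Its symmetry lets us spread a local degeneracy over the whole pattern using Hölder's inequality, in the spirit of the reflection arguments of Conlon and Lee [3]. For $s=3$ we use a hexagon and a trace inequality.

The second is a slice-rank substitute for the sunflower lemma whose loss does not depend on $n$. It is inspired by Naslund's bound for the Erdős–Ginzburg–Ziv constant [11].

## 2. Many sets with the same low-degree vertices give a core

Let $\mathcal F_G(U,m)$ be the family of sets $S\subseteq V(G)$ with $|S|\le m$ for which $U$ is exactly the set of vertices of degree less than $s$ in $G[S]$.

**Observation 2.** *Let $S_1,\dots,S_p\in\mathcal F_G(U,m)$ be not all equal. Put $Q=\bigcap S_l$ and $X=(\bigcup S_l)\setminus Q$. If every vertex of $Q$ has either no neighbours or at least $s$ neighbours in $X$, then $u(G)\le pm$.*

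*Proof.* Keep the non-empty set $X$ and its neighbours in $Q$. A vertex of $X\cap S_l$ is not in $U$, because $U\subseteq Q$. So it has at least $s$ neighbours in $S_l$, and all of them are kept. The kept vertices of $Q$ have at least $s$ neighbours in $X$. ∎

We use Tao's slice-rank lemma [14], his formulation of the method of Croot–Lev–Pach and Ellenberg–Gijswijt [4]. Let $\mathcal X$ be finite, let $p\ge2$, and let $f$ be a field-valued function on $\mathcal X^p$ that is non-zero exactly on the diagonal. A *slice* is a function of one variable times a function of the other variables. The lemma says that $f$ is not a sum of fewer than $|\mathcal X|$ slices.

**Lemma 3.** *There is $C_1=C_1(s)$ with the following property. If $G$ has maximum degree at most an integer $\Delta\ge3$ and $u(G)>C_1m\log\Delta$, then*
$$|\mathcal F_G(U,m)|\le(C_1\log\Delta)^{\binom s2m+1}.$$

*Proof.* Take $r=\lceil C\log\Delta\rceil$. For each $1\le i<s$, choose maps $h_{i,1},\dots,h_{i,r}:[\Delta]\to[i]$ such that every $i$-subset of $[\Delta]$ is mapped bijectively by at least one of them. Random maps work, since $\Delta^i(1-i!/i^i)^r<1$. (These are perfect hash families, as in colour-coding [1].) Choose a prime $p$ with $r<p\le2r$. For $z\in\mathbb F_p^\Delta$ define
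$$q_i(z)=\sum_{j=1}^r\prod_{a=1}^i\Big(\sum_{w:\,h_{i,j}(w)=a}z_w\Big).$$
Suppose $z$ has support $I$ with $|I|=i$. Then $q_i(z)$ equals $\prod_{w\in I}z_w$ times the number of $j$ for which $h_{i,j}$ is bijective on $I$. That number lies in $[1,r]$, so $q_i(z)\ne0$. Hence
$$q_1(z)=\dots=q_{s-1}(z)=0\quad\Longrightarrow\quad z=0\ \text{ or }\ |\operatorname{supp}z|\ge s.\tag{1}$$

Colour $V(G)$ randomly with $m$ colours. A set of size at most $m$ has no repeated colour with probability at least $m!/m^m\ge3^{-m}$. Fix a colouring for which the family $\mathcal X$ of such members of $\mathcal F_G(U,m)$ has size at least $3^{-m}|\mathcal F_G(U,m)|$.

Number the neighbours of each vertex by distinct elements of $[\Delta]$. For $S\in\mathcal X$ and a colour $g$, let $z^g(S)\in\mathbb F_p^\Delta$ be the indicator vector of $N(v)\cap S$, where $v$ is the vertex of $S$ of colour $g$. Put $z^g(S)=0$ if there is no such vertex. Define
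$$f(S_1,\dots,S_p)=\prod_{g=1}^m\prod_{i=1}^{s-1}\Big(1-q_i\big(z^g(S_1)+\dots+z^g(S_p)\big)^{p-1}\Big).$$
On the diagonal $f=1$.

Suppose that $f\neq0$ at a tuple off the diagonal, and define $Q,X$ as in Observation 2. If $v\in Q$ has colour $g$, then the support of $\sum_lz^g(S_l)$ corresponds exactly to $N(v)\cap X$. By (1) and Observation 2, $u(G)\le pm$, a contradiction. So $f$ is non-zero exactly on the diagonal.

The function $f$ depends on each $S_l$ through at most $s^2rm$ variables, namely the inner sums in the polynomials $q_i$ evaluated at the vectors $z^g(S_l)$. Its total degree in these variables is at most $(p-1)D$, where $D=\binom s2m$. Every monomial therefore has degree at most $D$ in the variables of some $S_l$. Grouping the monomials by this factor writes $f$ as a sum of at most
$$p\binom{s^2rm+D}{D}\le p(Cr)^D$$
slices. So $|\mathcal X|\le p(Cr)^D$, and the lemma follows. ∎

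Let $\rho(m)$ be such that every family of more than $\rho(m)^m$ sets of size at most $m$ contains a sunflower with $s$ petals. By [2, 13], we may take $\rho(m)=C\log(2m)$. The next lemma sharpens an argument from [7].

**Lemma 4.** *If $u(G)>sm$, then $|\mathcal F_G(U,m)|\le(4^s\rho(m))^m$.*

*Proof.* Give each vertex an independent label, equal to $a\ge0$ with probability $2^{-a-1}$. A member $S$ of the family contains no core, so $e(G[S])\le(s-1)m$. The probability that every vertex of $S$ is labelled by its degree in $G[S]$ is $2^{-|S|-2e(G[S])}\ge4^{-sm}$.

If the bound fails, we therefore find a sunflower $S_1,\dots,S_s$ in which each kernel vertex has the same degree in every $G[S_l]$. Such a vertex has equally many neighbours in each petal. Observation 2 then gives $u(G)\le sm$. ∎

## 3. The counting proposition and the proof of Theorem 1

**Proposition 5.** *There is $A=A(s)$ with the following property. Let $G$ have $n$ vertices and average degree at least $d\ge2s$. Let $T,\ell$ be positive integers with $T\ge A\tau\ell^\beta$ and $u(G)>AT$. Then there are a subgraph $G'$ of maximum degree at most $Ad$, a set $U$, and an integer $m\in[T\ell,AT\ell]$ such that*
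$$|\mathcal F_{G'}(U,m)|^{1/m}\ \ge\ \frac{(T/\tau)^{(s-2)/2}}{A\,\ell\,d^{A/\ell}}.\tag{2}$$

*Proof of Theorem 1 from Proposition 5.* Let $C_2$ be large in terms of $s$, $A$ and $C_1$.

(a) Take $\ell=\lceil\log d\rceil$ and $T=\lceil C_2\tau\ell^{s+5}\rceil$, and suppose $u(G)>C_2T\ell^2$. Since $m\ge\ell$, Lemma 3 and (2) give
$$C_2^{1/2}\,\ell^{(s+5)(s-2)/2-1}\le C\ell^{\binom s2},$$
with $C$ independent of $C_2$. For $s\ge3$ the exponent on the left is at least $\binom s2$, a contradiction. As $\tau\ge1$, this proves (a).

(b) Take $\ell=\lceil\log d\rceil$ and $T=\lceil C_2\tau(\log n)^\beta\rceil$, and suppose $u(G)>sAT\ell$. Then $m<n$. Since $\beta(s-2)/2\ge2$, the right side of (2) is at least $cC_2^{1/2}\log n$. By Lemma 4 the left side is at most $C\log n$, a contradiction.

(c) We may assume that $n$ is large. Take $T=1$ and $\ell=\lceil4A/\varepsilon\rceil\le\log n$. Then $1/\tau\ge n^\varepsilon\ge(\log n)^{12}\ge A\ell^\beta$. Suppose $u(G)>sA\ell$. The right side of (2) is at least $n^{\varepsilon/4}/(A\ell)\ge(\log n)^2/A$, which contradicts Lemma 4. ∎

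*Remark.* The Erdős–Rado sunflower conjecture says that $\rho$ can be taken bounded. In that case, taking $T=\lceil C_2\tau\ell^\beta\rceil$ in the proof of (b) replaces $\log n$ by $\log d$, so the exponent in (a) becomes $\beta+1\le7$. The title of the recent preprint [12] announces such a bound. I have not examined that preprint, and nothing here depends on it.

The rest of the paper proves Proposition 5. The constants $c,C$ below do not depend on $A$, which is chosen last.

## 4. Preliminaries

### 4.1 Bounding the maximum degree

We use the regularisation argument of Erdős and Simonovits [6]. Consider pairs $(G',d')$ where $2s\le d'\le d$ and $G'\subseteq G$ has average degree at least $d'$. Choose one minimising $n'(d')^{-s/(s-2)}$, where $n'=|V(G')|$. Since $G'$ contains a core, $A\tau\le AT<n'\le\tau(d')^3$, so $d'$ is large.

Delete edges until $e(G')=\lceil n'd'/2\rceil$. Put $R=2^{12}$, and let $X$ be the set of vertices of degree greater than $Rd'$. Then $|X|\le2n'/R$.

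Suppose that at least half of the edges meet $X$. Split $V(G')$ into $R$ parts of size at most $2n'/R$. The union of $X$ with some part spans at least $n'd'/(4R)$ edges on at most $4n'/R$ vertices, so it has average degree at least $d'/8$. Since $4\cdot8^3/R<1$, this contradicts minimality.

Now delete all edges meeting $X$, and replace $G,n,d$ by the resulting graph, $n'$ and $d'/2$. This multiplies $\tau$ by at most $8$ and does not increase $d$. So it suffices to prove the conclusion of Proposition 5 for $G$ itself, with a constant $C$ in place of $A$, assuming that $d$ is large and
$$e(G)\ge nd/2,\qquad \Delta:=\Delta(G)\le2^{13}d,\qquad T\ge\tau\ell^\beta,\qquad n\ge u(G)>AT.$$

### 4.2 Lifts

An *arc* is an ordered pair (tail, head) of adjacent vertices of $G$. A *$t$-lift* $\phi$ of a graph $P$ consists of

* a $t$-element multiset $W_x$ of vertices of $G$ for each vertex $x$ of $P$, and
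* a $t$-element multiset $M_{xy}$ of arcs for each edge $xy$ of $P$, whose tails form $W_x$ and whose heads form $W_y$.

We write $M_{yx}$ for the reversal of $M_{xy}$. Thus a $1$-lift is a homomorphism.

Lifts can be added. A lift $\psi$ is a *sublift* of $\phi$ if each of its multisets is contained in the corresponding multiset of $\phi$. In that case $\phi-\psi$ is also a lift.

Let $Z_t(P)$ be the number of $t$-lifts of $P$, with $Z_0(P)=1$, and put
$$\mu_t(P)=(n/t)^{v(P)-e(P)}d^{e(P)}.$$
We only consider $t\le3T$. The number of $t$-multisets from an $N$-set lies between $(N/t)^t$ and $(3(N+t)/t)^t$. A $t$-multiset has at most $\binom tj$ submultisets of size $j$. We use three further facts.

**(Trees)** Given a lift of a tree, a sublift defined on a subtree extends, one edge at a time, to a sublift on the whole tree. In particular, a $t$-lift of a tree is a sum of $t$ homomorphisms. A tree with $h$ edges has at most $n\Delta^h$ homomorphisms to $G$. So every forest $P$ of bounded size satisfies $Z_t(P)\le(C\mu_t(P))^t$.

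**(Gluing)** Suppose $P$ consists of $r$ copies of $P_0$ glued along a common subgraph $R$. In a uniformly random $t$-lift of $P$, the restrictions to the copies are independent and identically distributed (i.i.d.) given the restriction to $R$. By convexity,
$$Z_t(P)\ge Z_t(P_0)^r/Z_t(R)^{r-1}.\tag{3}$$

**(Sparsity)** For $D\subseteq V(G)$, let $D^+$ consist of $D$ and all vertices with at least $s$ neighbours in $D$. If $1\le j\le3T$ and $|D|\le3s^2j$, then there are at most $C^j$ multisets of at most $j$ arcs inside $D^+$.

To prove this, let $D$ be non-empty and suppose that $s|D|$ vertices outside $D$ each have at least $s$ neighbours in $D$. Repeatedly delete a vertex of $D$ that has fewer than $s$ remaining neighbours among these vertices, together with those neighbours. At most $(s-1)|D|$ outside vertices are deleted, so a core of order at most $CT$ remains. This is impossible, so $|D^+|\le(s+1)|D|$. Since $D^+$ contains no core, it spans at most $Cj$ arcs, and the claim follows.

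## 5. Patterns and the random walk

Let $k=\lfloor s/2\rfloor$. We choose a pattern $P$ and a partition of $V(P)$ into *blocks*.

* If $s$ is even, then $P=K_{k,k}$, and the blocks are its two sides.
* If $s=3$, then $P$ is the $6$-cycle, and the blocks are the three edges of a perfect matching.
* If $s\ge5$ is odd, then $P$ is the following graph $\Gamma$.

Consider a path $y\,x\,x'\,y'$, whose four vertices we call *types*. Put $(r_1,r_2,r_3,r_4)=(k,k,s,s)$. Take one copy of the path for each *cell* $\gamma\in[r_1]\times\dots\times[r_4]$. Given sets of types $\Sigma_1,\dots,\Sigma_4$, identify the vertices of type $z$ in two cells whenever $z\in\Sigma_a$ and the cells differ only in coordinate $a$. Merge parallel edges. The graph $\Gamma$ is obtained from
$$\Sigma_1=\{x',y'\},\qquad\Sigma_2=\{y,x\},\qquad\Sigma_3=\{y\},\qquad\Sigma_4=\{y'\}.$$

In $\Gamma$, the edges of type $xx'$ form disjoint copies of $K_{k,k}$. The edges of type $yx$ form $ks$ disjoint stars $K_{1,s}$ with centres of type $y$, and likewise for type $y'x'$. So
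$$v(\Gamma)=2ks(s+1),\qquad e(\Gamma)=ks^2(k+2).$$
One block consists of the vertices of types $y,x$, and the other of those of types $x',y'$.

For any choice of the sets $\Sigma_a$, fixing coordinate $a$ gives a subgraph that we call an *$a$-layer*. The whole graph consists of $r_a$ isomorphic $a$-layers glued along the subgraph $R_a$ induced by the types in $\Sigma_a$.

We restrict lifts of $\Gamma$ by a colouring. Repeatedly deleting vertices of degree below $d/4$ from $G$ leaves at least $nd/4$ edges, so $G$ has at least $cnd^3$ three-edge paths. By a random choice, we can colour $V(G)$ with the four types so that at least $cnd^3$ paths are coloured $y,x,x',y'$ in order. **For $\Gamma$, its subgraphs and its quotients, we count only lifts in which the multiset at a vertex of type $z$ consists of vertices of colour $z$.** The three facts in Section 4.2 remain valid.

In all three cases the blocks have a common size $b$, and deleting a block leaves a forest. Moreover, every vertex satisfies
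$$(\text{degree inside its block})+2\,(\text{degree outside its block})=s.\tag{4}$$
In particular, each block meets exactly $sb/2$ edges.

**Lemma 6.** *For $1\le t\le3T$, we have $Z_t(P)\ge(c\mu_t(P))^t$.*

*Proof.* The bound holds for a single edge, since $G$ has at least $nd$ arcs.

It also holds for the three-edge path, with or without the colouring. Indeed, each vertex lies on $O(\Delta^3)$ paths and $n>AT$. So a greedy choice gives at least $(cnd^3)^t/t!$ sets of $t$ vertex-disjoint, correctly coloured paths, and these give distinct lifts.

By (3) and (Trees), the bound is preserved by gluing along a forest. We obtain $K_{k,k}$ by gluing edges into a star and then gluing stars along their leaves. We obtain the $6$-cycle by gluing two paths at their ends. We obtain $\Gamma$ from the path by gluing in directions $1,2,3,4$ in turn, each time along a matching or an independent set. ∎

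The main estimate is the following lemma, proved in Section 6.

**Lemma 7 (few collisions).** *There is an integer $t\in(T,3T]$ with the following property. Take a uniformly random $t$-lift of $P$ and two distinct edges $wz,wz'$ of $P$. The expected number of distinct arcs common to $M_{wz}$ and $M_{wz'}$ is at most $C(\tau/T)^{1/\beta}t$.*

*Proof of Proposition 5 from Lemma 7.* Let $\phi_0$ be a uniformly random $t$-lift of $P$. Go through the blocks cyclically. At step $i$, with current block $\Pi$, let $\phi_i$ be a uniformly random lift that agrees with $\phi_{i-1}$ on $P-\Pi$. Each $\phi_i$ is uniformly distributed.

Regard each step as creating a new copy of $\Pi$ and of the edges meeting it. Then $(\phi_0,\dots,\phi_\ell)$ is a lift of a graph $\widetilde P$ with $v(P)+\ell b$ vertices and maximum degree at most $s$. Between the creation and the replacement of a vertex, every other block is replaced exactly once. By (4), all but at most $2v(P)$ vertices of $\widetilde P$ have degree $s$.

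Let $S$ be the set of vertices of $G$ used by this lift, so $|S|\le m:=(v(P)+\ell b)t$. Let $U$ be the set of vertices of degree less than $s$ in $G[S]$.

*The set $U$ is small.* We claim that the bound of Lemma 7 holds for any two edges at a vertex $w$ of $\widetilde P$. This is clear if both belong to one $\phi_i$. Otherwise they go to the old and the new copy of a single block $\Pi$.

For $K_{k,k}$ and $\Gamma$, their multisets are i.i.d. given the lift on $P-\Pi$, just as for two edges from $w$ to $\Pi$ in $P$. For the $6$-cycle, condition on the multisets at the two opposite vertices adjacent to $\Pi$. The old and new three-edge paths through $\Pi$ are then i.i.d., just as the two halves of the cycle are. This proves the claim.

Suppose $w$ has degree $s$ in $\widetilde P$ and $v\in W_w\cap U$. Each of the $s$ arc multisets at $w$ contains an arc with tail $v$, so two of them share such an arc. Hence
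$$\mathbb E|U|\le2v(P)t+C\ell(\tau/T)^{1/\beta}t\le Ct.$$

Write $\mathrm H$ for entropy. An indicator variable with mean $p$ has entropy at most $p(1+\log(1/p))\le p\log(n/t)+t/n$. Also $n/t\le n/\tau\le d^3$. Summing over the vertices of $G$ gives $\mathrm H(U)\le Ct\log d$.

*The walk has large entropy.* Put $K=(T/\tau)^{(s-2)/2}\le d^{s/2}$. Since a block meets $sb/2$ edges, $\mu_t(P)/\mu_t(P-\Pi)=(t/\tau)^{(s-2)b/2}\ge K^b$. By Lemma 6 and (Trees), the conditional entropy of each step is
$$\log Z_t(P)-\mathrm H(\phi_i|_{P-\Pi})\ \ge\ \log\frac{Z_t(P)}{Z_t(P-\Pi)}\ \ge\ bt\log(cK).$$
Therefore $\mathrm H(\phi_0,\dots,\phi_\ell)\ge \ell bt\log(cK)\ge m\log(cK)-Ct\log d$.

*Conclusion.* Given $S$, each vertex multiset has at most $(C\ell)^t$ possible values. Given the vertex multisets, each arc multiset has at most $C^t$ possible values, by (Sparsity). So at most $(C\ell)^m$ walks give the same $S$, and
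$$\mathrm H(S\mid U)\ge m\log(cK/\ell)-Ct\log d.$$
Since $S\in\mathcal F_G(U,m)$ and $t\le m/\ell$, some value of $U$ satisfies $|\mathcal F_G(U,m)|^{1/m}\ge cK/(\ell d^{C/\ell})$. This is (2). ∎

## 6. Proof of Lemma 7

In this section, $Z_j=Z_j(P)$, $v=v(P)$ and $e=e(P)$.

### 6.1 The choice of $t$

A lift can be written as an ordered sum of lifts of sizes $t_1,\dots,t_r$ in at most $\binom{t_1+\dots+t_r}{t_1,\dots,t_r}^{e}$ ways, because the splitting is determined by the arc multisets. Define
$$\lambda=\max_{1\le j\le T}Z_j^{1/j}(j/T)^e.$$
Let $j_0$ attain the maximum, and put $r=\lceil T/j_0\rceil$ and $T'=rj_0\in[T,2T]$. For $0\le h\le T$, adding an $h$-lift to $r$ lifts of size $j_0$ gives
$$Z_{h+T'}\ge Z_hZ_{j_0}^r\,(4r)^{-eT'}\ge Z_h(\lambda/8^e)^{T'}.$$

Let $t$ be the largest maximiser of $Z_t(\lambda/8^e)^{-t}$ over $0\le t\le3T$. The last inequality shows that $t>T$. By Lemma 6 and the choices of $\lambda$ and $t$,
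$$\lambda\ge c\mu_T(P),\qquad \frac{Z_{t-j}}{Z_t}\le\Big(\frac C\lambda\Big)^j,\qquad Z_j\le\big(\lambda(T/j)^e\big)^j\qquad(1\le j\le T).\tag{5}$$

Fix two edges as in Lemma 7. Let $\xi$ be the number of their distinct common arcs, and write $\mathbb E\xi=\eta t$. We may assume $0<\eta\le1$, and we must show that $\eta^\beta\le C\tau/T$. Put
$$j=\max\{1,\lfloor\eta T\rfloor\},\qquad B=\binom tj.$$
Let $B\theta$ be the expected number of $j$-multisets contained in both arc multisets. Then $\theta\le1$, and
$$T/j\le2/\eta,\qquad B\le(18/\eta)^j,\qquad\theta\ge(\eta/18)^j.\tag{6}$$
The first two bounds follow from $j\ge\eta T/2$ and $t\le3T$. For the third, note that $B\theta\ge\mathbb E\binom\xi j$. If $\eta T\ge1$, this is at least $\mathbb E\xi-j+1\ge1$. Otherwise $j=1$ and $\theta=\eta$.

We also need the following fact.

**(Hölder)** Suppose $r\ge2$ random $t$-multisets are conditionally i.i.d., and two of them have $B\theta$ common $j$-submultisets in expectation. Then all $r$ of them have at least $B\theta^{r-1}$ common $j$-submultisets in expectation.

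Indeed, let $g(\omega)$ be the conditional probability that one of them contains the $j$-multiset $\omega$. Then $\sum_\omega g(\omega)\le B$ and $\mathbb E\sum_\omega g(\omega)^2=B\theta$. Hölder's inequality gives $\mathbb E\sum_\omega g(\omega)^r\ge(B\theta)^{r-1}/B^{r-2}$.

### 6.2 Even $s$

Let the sides of $P$ be $x_1,\dots,x_k$ and $x'_1,\dots,x'_k$. Let $\mathcal C_i$ be the set of $j$-multisets contained in all of $M_{x_ix'_1},\dots,M_{x_ix'_k}$. By symmetry, (Gluing) and (Hölder), $\mathbb E|\mathcal C_i|\ge B\theta^{k-1}$.

Given $W_{x'_1},\dots,W_{x'_k}$, the sets $\mathcal C_i$ are i.i.d., and their members have at most $B$ possible multisets of heads. By convexity, the expected number of tuples $(\omega_1,\dots,\omega_k)\in\prod_i\mathcal C_i$ with a common multiset of heads is at least
$$(B\theta^{k-1})^k/B^{k-1}=B\theta^{k(k-1)}.$$
Such a tuple is a $j$-lift of $K_{1,k}$. Subtracting $\omega_i$ from every arc multiset at $x_i$ leaves a $(t-j)$-lift of $P$. Hence
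$$B\theta^{k(k-1)}\le Z_j(K_{1,k})\frac{Z_{t-j}}{Z_t}\le\Big(\frac{Cnd^k}{j\lambda}\Big)^j.$$
Using $B\ge(T/j)^j$, (5) and (6), we get
$$\eta^{k(k-1)}\le C(n/T)^{(k-1)^2}d^{-k(k-1)}=C(\tau/T)^{(k-1)^2}.$$
This is the required bound, since $\beta=k/(k-1)$.

### 6.3 The case $s=3$

Let $\mathbf M_t$ be the symmetric matrix, indexed by $t$-multisets of vertices, whose $(X,Y)$ entry counts the multisets of arcs with tails $X$ and heads $Y$. Then $Z_t=\operatorname{tr}\mathbf M_t^6$.

The number $B\theta Z_t$ counts lifts together with a common $j$-submultiset $\omega$ on our two edges. Given the multiset $X$ of heads of $\omega$, there are at most $\Delta^j$ choices for $\omega$. Removing $\omega$ from both edges leaves a $(t-j)$-lift of the two-edge path. So
$$B\theta Z_t\le\Delta^j\sum_{X,Y,Y'}\mathbf M_{t-j}^2(Y,Y')\,\mathbf M_t^4(X+Y',X+Y)=\Delta^j\operatorname{tr}\big(L^{\mathsf T}(I\otimes\mathbf M_{t-j}^2)L\,\mathbf M_t^4\big).$$
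Here $I$ is the identity matrix on $j$-multisets. The entry $L((X,Y),W)$ is $1$ if $X+Y=W$ and $0$ otherwise. The matrix $L^{\mathsf T}L$ is diagonal with entries at most $B$, so $\|L\|_{\mathrm{op}}^2\le B$.

Hölder's inequality for the Schatten norms with exponents $3$ and $3/2$ now gives
$$B\theta Z_t\le\Delta^jB\,\big((Cn/j)^jZ_{t-j}\big)^{1/3}Z_t^{2/3}.$$
Here $\lambda\ge cd^6$ and $\tau=n/d^3$. By (5) and (6), $\eta^3\le C\tau/j\le C\tau/(\eta T)$. Thus $\eta^4\le C\tau/T$.

### 6.4 Odd $s\ge5$

A *line in direction $a$* is a set of $r_a$ cells that differ only in coordinate $a$. Because of the colouring, two edges from a vertex to vertices of different types have no common arc. Reversing the path exchanges directions $1\leftrightarrow2$ and $3\leftrightarrow4$, and the argument below applies equally after this exchange. So it is enough to treat two edges of type $xx'$ on a line in direction $2$, and two edges of type $y'x'$ on a line in direction $4$.

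We use four quotients of $\Gamma$. In each row below, $H^*$ is obtained from $H$ by adding the type $z$ to $\Sigma_a$. The type $w$ is the neighbour of $z$ that already lies in $\Sigma_a$.

| $H$ | $a$ | $w$ | $z$ | $H^*$ |
|---|---|---|---|---|
| $\Gamma$ | 2 | $x$ | $x'$ | $\Gamma_2$ |
| $\Gamma$ | 4 | $y'$ | $x'$ | $\Gamma_4$ |
| $\Gamma_2$ | 2 | $x'$ | $y'$ | $\Gamma_{22}$ |
| $\Gamma_2$ | 4 | $y'$ | $x'$ | $\Gamma_{24}$ |

The next lemma says that collisions on one line allow us to split off a lift of the whole quotient. It holds for arbitrary sizes $1\le j\le t$, not only those chosen in Section 6.1.

**Lemma 8 (folding).** *Fix a row of the table and put $B=\binom tj$. In a uniformly random $t$-lift of $H$, let $B\theta$ be the expected number of common $j$-submultisets on two edges of type $wz$ on a line in direction $a$. Then*
$$\frac{Z_j(H^*)\,Z_{t-j}(H)}{Z_t(H)}\ge B^{-\kappa}\,\theta^{k^2s(s-1)},$$
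*where $\kappa=e(\Gamma)-v(\Gamma)$ if $H=\Gamma$, and $\kappa=C$ if $H=\Gamma_2$.*

*Proof.* Let $J\subseteq H$ be the union of the paths in a sub-box of cells in which coordinate $a$ is free. Call a lift of $J$ *folded* if, on each line in direction $a$, all edges of type $wz$ carry the same multiset. Let $X_J$ be the number of folded $j$-sublifts of the random lift restricted to $J$.

Start with the given line, so that $J$ is a tree. By (Gluing) and (Hölder), its $r_a$ edges of type $wz$ have at least $B\theta^{r_a-1}$ common $j$-submultisets in expectation. By (Trees), each of these extends to a folded sublift on $J$. Thus
$$B^{e(J)-v(J)}\,\mathbb EX_J\ge\theta^{r_a-1}.$$

Now free the other three coordinates in increasing order. Freeing coordinate $a'$ replaces $J$ by a graph $J'$ consisting of $r=r_{a'}$ copies of $J$ glued along $J\cap R_{a'}$. Condition on the lift on $R_{a'}$. For a $j$-lift $\omega$ of $J\cap R_{a'}$, let $g(\omega)$ be the conditional expected number of folded sublifts on $J$ that restrict to $\omega$. Suppose that at most $B^h$ of the values $g(\omega)$ are non-zero. Then (Gluing) and convexity give
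$$\mathbb EX_{J'}=\mathbb E\sum_\omega g(\omega)^r\ge(\mathbb EX_J)^r/B^{h(r-1)}.$$
We can always take $h=C$.

If $H=\Gamma$, we can take $h$ to be the number of components of $J\cap R_{a'}$. Indeed, this graph is a matching or an independent set, except when $(a,a')=(4,1)$. In that case it is a single star, and a folded lift puts the same multiset on all its edges. So $h=v(J\cap R_{a'})-e(J\cap R_{a'})$, and the inequality becomes
$$B^{e(J')-v(J')}\,\mathbb EX_{J'}\ge\big(B^{e(J)-v(J)}\,\mathbb EX_J\big)^r.$$

After the three steps, in either case,
$$\mathbb EX_H\ge B^{-\kappa}\theta^{(1-1/r_a)k^2s^2}\ge B^{-\kappa}\theta^{k^2s(s-1)}.$$
Folded lifts of $H$ correspond to lifts of $H^*$. Subtracting a folded $j$-sublift leaves a $(t-j)$-lift of $H$. So $\mathbb EX_H\le Z_j(H^*)Z_{t-j}(H)/Z_t(H)$. ∎

Next we count lifts of the quotients. Put $\alpha=(d^sn/T)^{ks}$. By (5) and the identity $ks-1=(k+1)(s-2)$,
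$$\lambda/\alpha\ge c\,(T/\tau)^{ks(k+1)(s-2)}\ge c.\tag{7}$$
For $1\le j\le T$ define
$$\bar Z_j=\big(\lambda(T/j)^e\big)^j,\qquad N_j=(d^sn/j)^{ksj},\qquad F_j=\bar Z_j^{1/k}N_j^{1-1/k},$$
and put $F_0=1$. Explicitly,
$$F_j=\big(\lambda^{1/k}\alpha^{1-1/k}(T/j)^\nu\big)^j,\qquad\text{where }\nu=e/k+(k-1)s.$$
By (5) and (7), $Z_j\le\bar Z_j$ and $N_j\le C^j\bar Z_j$.

**Lemma 9.** *For every $1\le j\le T$, each of the four quotients has at most $C^jF_j$ lifts of size $j$.*

*Proof.* **The graph $\Gamma_{22}$.** This graph is isomorphic to a $2$-layer of $\Gamma$. The subgraph $R_2$ of $\Gamma$ consists of $ks$ stars $K_{1,s}$, so $Z_j(R_2)\le C^jN_j$. By (3),
$$Z_j(\Gamma_{22})\le Z_j^{1/k}Z_j(R_2)^{1-1/k}\le C^jF_j.$$

**The graphs $\Gamma_4$ and $\Gamma_{24}$.** Let $\Lambda$ be a $4$-layer of $\Gamma$. Its edges of type $x'y'$ form a matching of size $ks$. For a $j$-lift $\psi$ of this matching, let $\operatorname{ext}(\psi)$ be the number of its extensions to $\Lambda$. We claim that
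$$\operatorname{ext}(\psi)\le(Cd^{ks})^j.\tag{8}$$

The layer $\Lambda$ contains $k$ stars of type $yx$. Extend each star by one edge of type $xx'$ at each leaf, obtaining a tree with $s$ legs of length two. The multisets at the leaves of this tree are given by $\psi$. Given an extension of $\psi$, decompose its restriction to the tree into $j$ homomorphisms. For each homomorphism, record one walk starting from the image of each leaf, as follows.

* If the $s$ vertices of type $x$ have distinct images, record the first step along each leg.
* Otherwise, choose two legs on which these images agree. Record both steps along one of them, no step along the other, and the first step along each remaining leg.

Over all $k$ trees we record $ksj$ walks, each of length at most two and with total length $ksj$. Their starting points are given by $\psi$. So there are at most $(3\Delta)^{ksj}$ possible records.

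Let $D$ be the set of vertices occurring in $\psi$ or in the record, so $|D|\le3ksj$. Every vertex of colour $x$ used by the extension lies in $D$. Every vertex of colour $y$ that it uses lies in $D$ or has $s$ distinct neighbours in $D$. So the extension lies inside $D^+$, and (Sparsity) gives (8).

The subgraph $R_4$ consists of $ks$ isolated vertices, so $Z_j(R_4)\le(Cn/j)^{ksj}$. By (8) and (3),
$$Z_j(\Gamma_4)=\sum_\psi\operatorname{ext}(\psi)^s\le(Cd^{ks})^{j(s-1)}Z_j(\Lambda)\le C^jZ_j^{1/s}N_j^{1-1/s}\le C^jF_j.$$
The last step uses $Z_j\le\bar Z_j$, $N_j\le C^j\bar Z_j$ and $s\ge k$. Since $\Gamma_{24}$ is a quotient of $\Gamma_4$, we also have $Z_j(\Gamma_{24})\le Z_j(\Gamma_4)$.

**The graph $\Gamma_2$.** Take a uniformly random $j$-lift of $\Gamma_2$, and put $i=\lceil j/s^2\rceil$. Fix a star with centre of type $y'$. Decompose its lift into $j$ homomorphisms by any fixed rule. Let $\mathcal E$ be the event that at least $j/2$ of them are not injective on the leaves.

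Suppose first that $\mathbb P(\mathcal E)\ge1/2$. On $\mathcal E$, some two edges of the star share at least $i$ arcs, counted with multiplicity. So some fixed pair of edges has a common $i$-submultiset with probability at least $1/s^2$. These edges lie on a line in direction $4$. Thus the last row of Lemma 8 applies, with sizes $(j,i)$ in place of $(t,j)$ and with $\theta\ge C^{-j}$.

Suppose instead that $\mathbb P(\mathcal E)<1/2$. Let $D$ be the set of vertices used at the leaves of the star, and fix one edge of the star. Outside $\mathcal E$, its multiset contains $i$ arcs inside $D^+$, counted with multiplicity. Condition on the lift on the subgraph $R_2$ of $\Gamma_2$. This subgraph contains all vertices of type $x'$, so $D$ is determined. Let $g(\omega)$ be the conditional probability that the multiset on our edge contains the $i$-multiset $\omega$.

The sum of $g(\omega)$ over $\omega$ inside $D^+$ has expectation at least $1/2$. By (Sparsity), it has at most $C^j$ terms. Cauchy–Schwarz gives $\mathbb E\sum_\omega g(\omega)^2\ge C^{-j}$. By (Gluing), the third row of Lemma 8 applies, again with sizes $(j,i)$ and $\theta\ge C^{-j}$.

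In both cases, the bounds already proved give
$$Z_j(\Gamma_2)\le C_3^{\,j}\,F_i\,Z_{j-i}(\Gamma_2)$$
for some constant $C_3\ge1$. Also $F_iF_{j-i}\le2^{\nu j}F_j$, because $j^j\le2^ji^i(j-i)^{j-i}$. Since $i\ge j/s^2$, induction on $j$ gives $Z_j(\Gamma_2)\le(2^\nu C_3)^{s^2j}F_j$. ∎

Now return to the values $t,j,B,\theta,\eta$ of Section 6.1. Lemma 8 with $H=\Gamma$, Lemma 9 and (5) give
$$B^{v-e}\theta^{k^2s(s-1)}\le(C/\lambda)^jF_j.$$
Take $j$-th roots and use (6):
$$(\lambda/\alpha)^{1-1/k}\le C\eta^{-(e-v+k^2s(s-1)+\nu)}.$$
Here $e-v=k^2s^2-2ks$ and $\nu=s^2(k+2)+(k-1)s$. With $s=2k+1$, this gives
$$e-v+k^2s(s-1)+\nu=s(4k^3+3k^2+4k+1).$$
By (7), $(\lambda/\alpha)^{1-1/k}\ge c(T/\tau)^{s(k^2-1)(2k-1)}$. Finally,
$$6(k^2-1)(2k-1)-(4k^3+3k^2+4k+1)=8k^3-9k^2-16k+5,$$
which equals $1$ at $k=2$ and increases for $k\ge2$. Since $\eta\le1$, we conclude that $\eta^6\le C\tau/T$.

This proves Lemma 7, and with it Proposition 5 and Theorem 1. ∎
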